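\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{openproblem}{Open Problem}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\bI}{\mathbf I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Lip}{Lip}
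\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Federer's characterization in arbitrary codimension:\\ integral currents in metric spaces
\footnote{{\it Keywords\,}: metric current, integral current, finite perimeter, Federer's characterization, measure theoretic boundary, Hausdorff content.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Federer's characterization of sets of finite perimeter to currents of every dimension in every complete metric space. An integer rectifiable $k$-current is an integral current if and only if its measure theoretic boundary, counted with multiplicity, has finite $(k-1)$-dimensional Hausdorff measure. No doubling condition or Poincar\'e inequality is assumed, and the constants depend only on $k$.
\end{abstract}

\section{Introduction}

Whether a measurable set $E\subset\R^n$ has finite perimeter can be decided from its infinitesimal behavior at individual points. Let $\partial^*E$ be the set of points where neither $E$ nor its complement has density zero. Federer \cite[4.5.11]{Fed} proved that the perimeter is finite precisely when $\cH^{n-1}(\partial^*E)<\infty$. In complete metric spaces with a doubling measure and a $(1,1)$-Poincar\'e inequality, Ambrosio \cite{A} proved that the corresponding condition is necessary. Lahti \cite{L1} obtained a characterization in which $\partial^*E$ is replaced by a larger, fine boundary. He later proved Federer's statement itself \cite{L2}, and then showed that only points where both lower densities exceed a fixed constant need to be counted \cite{L3}.

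These results concern subsets of the ambient space, and they rely on its Poincar\'e inequality. Sets of finite perimeter are the top-dimensional case of the integral currents of Federer and Fleming \cite{FF}, which Ambrosio and Kirchheim \cite{AK} defined in all complete metric spaces. In this paper we prove Federer's characterization in that generality. The closest earlier results that we know of for lower-dimensional currents are of two kinds. Some use the closed support of the boundary \cite[4.1.20]{Fed}, which is the analog of the topological boundary of a set and can fill an open set even for an integral current. Others assume finite mass or finite size and deduce rectifiability \cite{FF,Wh,AK,AG}.

Let $T$ be an integer rectifiable $k$-current of finite mass in a complete metric space $X$. We measure how far $T$ is from being a cycle in the ball $B(x,r)$ by
\begin{equation}\label{eq:Theta}
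\Theta(T,x,r):=\inf_Z\left\{\frac{\Vert T-Z\Vert(B(x,r))}{r^k}+\frac{\Vert\partial Z\Vert(B(x,r))}{r^{k-1}}\right\},
\end{equation}
where $Z$ ranges over the integral $k$-currents in $X$. This is a rescaled local flat norm of $\partial T$. Put $\Theta^*(T,x):=\limsup_{r\to0}\Theta(T,x,r)$ and
\[
\partial^*T:=\{x:\,\Theta^*(T,x)>0\},\qquad \Sigma_\gamma T:=\{x:\,\Theta^*(T,x)\ge\gamma\}.
\]
We call $\partial^*T$ the \emph{measure theoretic boundary} of $T$; the function $\Theta^*$ plays the role of its multiplicity. If $T$ is integration over a set $E\subset\R^k$, then $\partial^*T=\partial^*E$ and $\Theta^*$ is bounded, see Example \ref{ex:sets}. The remaining notation is explained in Section \ref{sec:prelis}.

\begin{theorem}\label{thm:main}
For each $k\ge1$ there are constants $\gamma>0$ and $C\ge1$ with the following property. Let $X$ be a complete metric space, $\Omega\subset X$ an open set, and $T$ an integer rectifiable $k$-current in $X$. Then the following are equivalent:
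\begin{enumerate}
\item[(1)] $\partial T$ has finite mass in $\Omega$;
\item[(2)] $\int_{\partial^*T\cap\Omega}\Theta^*(T,x)\,d\cH^{k-1}(x)<\infty$;
\item[(3)] $\int_{\Sigma_\gamma T\cap\Omega}\Theta^*(T,x)\,d\cH^{k-1}(x)<\infty$.
\end{enumerate}
If they hold, then as measures on $\Omega$,
\[
C^{-1}\Vert\partial T\Vert\le\Theta^*(T,\cdot)\,\cH^{k-1}\le C\Vert\partial T\Vert,
\]
the set $\partial^*T\cap\Omega$ is countably $\cH^{k-1}$-rectifiable, and $(\partial^*T\setminus\Sigma_\gamma T)\cap\Omega$ is $\cH^{k-1}$-negligible.
\end{theorem}

In particular, $T$ is a cycle if and only if $\cH^{k-1}(\partial^*T)=0$. If the upper $k$-densities of $\Vert T\Vert$ are bounded, then $T$ is an integral current if and only if $\cH^{k-1}(\partial^*T)<\infty$. To our knowledge, both statements are new already for surfaces in $\R^3$. We give applications to subsets of metric cycles and to singularities of Sobolev maps. The theorem does not contain the results of \cite{L2,L3}: a space with a Poincar\'e inequality need not carry a suitable current, and we work with upper densities.

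The implication from (1) to (2) is easy and is proved in Section \ref{sec:necessity}. The substance is the implication from (3) to (1), proved in Section \ref{sec:sufficiency}. The difficulty is that the scale at which $T$ begins to look like a cycle depends on the point in an uncontrolled way. Federer overcomes this by working on one line at a time. At the end of \cite{L1} it is asked whether a similar argument is available for general curves; Example \ref{ex:curves} shows that it is not.

Instead, we approximate $T$ by an integral current that nearly minimizes a flat norm in which masses are replaced by sums over coverings by balls. We show that its boundary essentially avoids every set on which $T$ is uniformly close to being a cycle. A nested balls argument then removes the uniformity. Several ingredients have precedents. Nested balls are used to produce boundary points in \cite{L2,L3}, and the flat norm with a scale parameter is studied in \cite{MV}. Minimizing a covering and then comparing on balls is in the spirit of \cite{Pap}. Lemmas \ref{lem:step} and \ref{lem:isop} are a version for currents of the isoperimetric inequality for Hausdorff content in \cite{LLNR}, and we prove them by the decomposition method of \cite{Gro,AK,W}.

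\section{Preliminaries}\label{sec:prelis}

Throughout, $(X,d)$ is a complete metric space, $k\ge1$, and $m:=k-1$. Balls are closed and come with a center and a positive radius. The letter $C$ denotes constants that depend only on the dimension of the currents involved, unless we say otherwise. To include the case $m=0$, recall that $\cH^0$ is the counting measure, and regard $\R^0$ as a point of Lebesgue measure one.

For a finite Borel measure $\mu$ and a Borel set $A$, the density theorem \cite[2.10.19]{Fed}, applied to the level sets of the upper density, gives
\begin{equation}\label{eq:density}
\int_A\limsup_{r\to0}\frac{\mu(B(x,r))}{r^m}\,d\cH^m(x)\le C\mu(A).
\end{equation}
If $\pi\colon X\to\R^m$ is Lipschitz and $\cH^m(A)$ is finite (zero), then $A\cap\pi^{-1}(y)$ is finite (empty) for almost every $y$, by Eilenberg's inequality \cite[2.10.25]{Fed}.

We use the currents of \cite{AK}. An $l$-current $R$ acts on tuples $(f,\pi_1,\dots,\pi_l)$ of Lipschitz functions with $f$ bounded. It is continuous under pointwise convergence of the $\pi_i$ with bounded Lipschitz constants, and it has a finite mass measure $\Vert R\Vert$, which we take to be concentrated on a $\sigma$-compact set. Its boundary is the functional $\partial R(f,\pi):=R(1,f,\pi)$, and $R$ is \emph{normal} if $\partial R$ has finite mass. We write $\cI_l(X)$ for the integer rectifiable currents and $\bI_l(X)$ for the integral currents, that is, the normal elements of $\cI_l(X)$.

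For an open set $\Omega$, let $\Lip_\Omega$ be the space of bounded Lipschitz functions whose support has positive distance from $X\setminus\Omega$. Given $T\in\cI_k(X)$, we say that \emph{$\partial T$ has finite mass in $\Omega$} if there is a finite Borel measure $\mu$ on $\Omega$, concentrated on a $\sigma$-compact set, with
\begin{equation}\label{eq:finite mass}
|\partial T(f,\pi)|\le\int|f|\,d\mu
\end{equation}
for all $f\in\Lip_\Omega$ and all $\pi\colon X\to\R^m$ with $1$-Lipschitz components. The least such measure is denoted by $\Vert\partial T\Vert$. For $\Omega=X$ the condition means that $T\in\bI_k(X)$.

A \emph{family} is a countable set of balls. For a family $\cB$, an integer $l\ge0$ and a set $A$, we write
\[
|\cB|_l:=\sum_{B(x,r)\in\cB}r^l,\qquad \cB[A]:=\{B\in\cB:\,B\cap A\ne\emptyset\}.
\]
Tripling all radii gives the family $3\cB$. We say that $\cB$ \emph{carries} a current $R$ if $\Vert R\Vert(X\setminus\bigcup\cB)=0$. We need the following standard facts.

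\paragraph{Rectifiability.} If $Z\in\bI_l(X)$ and $l\ge1$, then $\partial Z\in\bI_{l-1}(X)$ \cite[Theorem 8.6]{AK}. If $R\in\cI_l(X)$, then $\Vert R\Vert$ is concentrated on a countably $\cH^l$-rectifiable set $S$ with $\cH^l\res S\le C\Vert R\Vert$ \cite[Section 9]{AK}. Hence for every Borel set $A$ and every $\eps>0$, the current $R\res A$ is carried by a family $\cB$ with radii less than $\eps$ and
\begin{equation}\label{eq:mass to cover}
|\cB|_l\le C\Vert R\Vert(A)+\eps.
\end{equation}

\paragraph{Slicing by spheres} \cite[Section 5]{AK}. Let $Z$ be a normal $l$-current, $l\ge1$, and let $x\in X$. For almost every $\tau>0$ the current $Z\res B(x,\tau)$ is normal, and
\[
\partial(Z\res B(x,\tau))=(\partial Z)\res B(x,\tau)+\langle Z,\tau\rangle.
\]
The slice $\langle Z,\tau\rangle$ is concentrated on the sphere $\{d(\cdot,x)=\tau\}$, and for Borel sets $A$ we have $\int\Vert\langle Z,\tau\rangle\Vert(A)\,d\tau\le\Vert Z\Vert(A)$. So if $\cB$ carries $Z\res B(x,L)$, then for almost every $\tau<L$ the slice is carried by the family $\cB_\tau$ of those balls of $\cB$ that meet the sphere. A ball of radius $r$ meets the sphere only for $\tau$ in an interval of length $2r$, and so
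\begin{equation}\label{eq:slice cover}
\int_0^L|\cB_\tau|_{l-1}\,d\tau\le2|\cB[B(x,L)]|_l.
\end{equation}

\paragraph{One-dimensional slices} \cite[Theorems 5.6 and 5.7]{AK}. Let $\pi\colon X\to\R^m$ have $1$-Lipschitz components and let $T\in\cI_k(X)$. For almost every $y\in\R^m$ there is a slice $T_y\in\cI_1(X)$, concentrated on $\pi^{-1}(y)$ and linear in $T$ up to null sets of $y$, with
\begin{equation}\label{eq:slices}
\partial T(f,\pi)=\pm\int\partial T_y(f)\,dy,\qquad\int\Vert T_y\Vert(A)\,dy\le\Vert T\Vert(A).
\end{equation}
If $Z\in\bI_k(X)$, then $Z_y\in\bI_1(X)$ and $\int\Vert\partial Z_y\Vert(A)\,dy\le\Vert\partial Z\Vert(A)$. For $m=0$ we put $T_y:=T$.

\paragraph{Banach spaces.} Suppose that $X$ is a Banach space. Then $\bI_k(X)$ is dense in $\cI_k(X)$ with respect to mass. Indeed, an element of $\cI_k(X)$ is a mass convergent sum of Lipschitz images of integer-valued integrable functions on compact subsets of $\R^k$ \cite[Theorem 4.5]{AK}. The maps extend to $\R^k$ by \cite{JLS}, and the functions can be approximated in $L^1$ by integer-valued step functions.

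Let $P\in\bI_l(X)$, $l\ge1$, be a cycle supported in $B(x,t)$. The cone over $P$ with vertex $x$ is a current $Q\in\bI_{l+1}(X)$ supported in $B(x,t)$ with $\partial Q=P$. It is concentrated on the cone over any $\sigma$-compact set on which $P$ is concentrated; see \cite[Section 10]{AK} and \cite[Section 2]{W}. The cone over the part in $B(x,t)$ of a ball of radius $s$ is covered by at most $1+t/s$ balls of radius $3s$. Thus if $P$ is carried by a family $\cB$ with radii at most $t$, then $Q$ is carried by a family $\cQ$ with
\begin{equation}\label{eq:cone}
|\cQ|_{l+1}\le Ct|\cB|_l.
\end{equation}

\section{The measure theoretic boundary}\label{sec:boundary}

In this section and the next two we fix $T\in\cI_k(X)$ and write $\Theta(x,r)$ and $\Theta^*(x)$.

The function $\Theta(\cdot,r)$ is an infimum of upper semicontinuous functions, and $\Theta(x,r)\le(r'/r)^k\Theta(x,r')$ for $r\le r'$. Hence the functions $\sup_{r<r_0}\Theta(\cdot,r)$ and $\Theta^*$ are Borel. The choice $Z=0$ shows that $\Theta^*$ is at most $\limsup_{r\to 0}r^{-k}\Vert T\Vert(B(\cdot,r))$. In particular, $\partial^*T$ lies in the separable set $\spt T$.

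\begin{example}\label{ex:sets}
Let $T$ be integration over a set $E\subset\R^k$ of finite measure. The integral $k$-currents in $\R^k$ are the integer-valued $\mathrm{BV}$ functions. Write $B=B(x,r)$ and $a:=\min\{|B\cap E|,|B\setminus E|\}$. Testing with $0$ and with $\chi_{B(x,2r)}$ gives $\Theta(x,r)\le r^{-k}a$. Conversely, for $v\in\mathrm{BV}(\R^k)$ with mean $v_B$ on $B$, the Poincar\'e inequality gives
\[
a\le\int_B|\chi_E-v_B|\le\int_B|\chi_E-v|+Cr\Vert Dv\Vert(B).
\]
So $\Theta(x,r)$ is comparable to $r^{-k}a$. Since $|B\cap E|/|B|$ is continuous in $r$, we get $\partial^*T=\partial^*E$.
\end{example}

\begin{remark}
The weight $\Theta^*$ cannot be dropped from Theorem \ref{thm:main}. Take disjoint planar disks with radii $2^{-i}$ and multiplicities $2^i$ that accumulate at one point. The resulting current has finite mass and $\cH^1(\partial^*T)<\infty$, but its boundary has infinite mass. Integrality is also essential. For a smooth bump function on $\R^k$, the analog of $\Theta^*$ with real coefficients vanishes identically.
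\end{remark}

In the proof we use a variant of $\Theta$ that ignores multiplicities. Put
\[
\vartheta(x,r):=\inf\big\{r^{-k}|\cR|_k+r^{-m}|\cP|_m\big\},
\]
where the infimum is over $Z\in\bI_k(X)$ and families $\cR$ and $\cP$ that carry $(T-Z)\res B(x,r)$ and $(\partial Z)\res B(x,r)$, respectively.

\begin{lemma}\label{lem:theta}
We have $\vartheta\le C_0\Theta$ with $C_0=C_0(k)$. If $r'\le r$ and $B(x',r')\subset B(x,r)$, then $\vartheta(x',r')\le(r/r')^k\vartheta(x,r)$.
\end{lemma}

\begin{proof}
For the first claim apply \eqref{eq:mass to cover} to $T-Z$ and to $\partial Z$. For the second, use the same competitors on both balls.
\end{proof}

\section{Necessity of $\int\Theta^*\,d\cH^{k-1}<\infty$}\label{sec:necessity}

\begin{theorem}\label{thm:necessity}
If $\partial T$ has finite mass in $\Omega$, then $\Theta^*\cH^m\le C\Vert\partial T\Vert$ on $\Omega$, and $\partial^*T\cap\Omega$ is countably $\cH^m$-rectifiable.
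\end{theorem}

\begin{proof}
Let $\mu$ satisfy \eqref{eq:finite mass}, let $x\in\Omega$, and choose $\phi\in\Lip_\Omega$ equal to $1$ near $x$. By the product rule,
\[
\partial(T\res\phi)(f,\pi)=\partial T(\phi f,\pi)-T(f,\phi,\pi),
\]
so $T\res\phi$ is normal. Hence $Z:=T\res B(x,\tau)\in\bI_k(X)$ for almost every small $\tau$. On the open ball $U$ of center $x$ and radius $\tau$ we have $\partial Z=\partial T$, and so $\Vert\partial Z\Vert\le\mu$ on $U$. Using $Z$ in \eqref{eq:Theta} gives $\Theta(x,r)\le r^{-m}\mu(B(x,r))$ for $r<\tau$. The first claim now follows from \eqref{eq:density}.

Applied in $U$ with the measure $\Vert\partial Z\Vert$, the first claim shows that $\cH^m\res(\partial^*T\cap U)$ is absolutely continuous with respect to $\Vert\partial Z\Vert$. The latter is concentrated on a countably $\cH^m$-rectifiable set. Countably many such balls $U$ cover $\partial^*T\cap\Omega$.
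\end{proof}

\section{Sufficiency of $\int\Theta^*\,d\cH^{k-1}<\infty$}\label{sec:sufficiency}

\begin{theorem}\label{thm:sufficiency}
There is $\gamma=\gamma(k)>0$ such that if the measure $\nu:=\Theta^*\cH^m\res(\Sigma_\gamma T\cap\Omega)$ is finite, then $\partial T$ has finite mass in $\Omega$ and $\Vert\partial T\Vert\le C\nu$.
\end{theorem}

Theorems \ref{thm:necessity} and \ref{thm:sufficiency} together give the equivalence in Theorem \ref{thm:main}. They also give
\[
\Theta^*\cH^m\le C\Vert\partial T\Vert\le C^2\,\Theta^*\cH^m\res\Sigma_\gamma T\qquad\text{on }\Omega,
\]
and the remaining assertions of Theorem \ref{thm:main} follow.

To prove Theorem \ref{thm:sufficiency}, embed $X$ isometrically in a Banach space $Y$ and replace $\Omega$ by $Y\setminus(X\setminus\Omega)$. Masses are preserved, and test functions extend to $Y$. The function $\Theta^*$ can only decrease on $X$, and it vanishes off $X$. \emph{We therefore assume in the rest of this section that $X$ is a Banach space.}

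We begin with two lemmas on cycles, which we prove together. Their estimates involve only coverings and not masses.

\begin{lemma}\label{lem:step}
For every $l\ge1$ there are $\alpha\in(0,1)$ and $C_1\ge2$, depending only on $l$, with the following property. Let $P\in\bI_l(X)$ be a cycle carried by a family $\cP$ with $|\cP|_l<\infty$. Suppose that $A\subset X$ and $t_0>0$ satisfy
\[
|\cP[B(x,t)]|_l<\alpha t^l\qquad\text{for all }x\in A\text{ and }t\in[t_0,16t_0].
\]
Then there are a number $v\ge|\cP[A]|_l/C_1$, a current $Q\in\bI_{l+1}(X)$ supported within distance $t_0$ of $A$, and families $\cQ$, $\cN$ and $\cP'\subset\cP$, such that $\cQ$ carries $Q$, $\cP'\cup\cN$ carries $P-\partial Q$, and
\[
|\cP'|_l+|\cN|_l\le|\cP|_l-v,\qquad|\cQ|_{l+1}+|\cN|_{l+1}\le C_1t_0v.
\]
\end{lemma}

\begin{lemma}\label{lem:isop}
Let $l\ge1$ and let $P\in\bI_l(X)$ be a cycle with bounded support, carried by a family $\cP$ with $|\cP|_l<\infty$. Then $P=\partial Q$ for some $Q\in\bI_{l+1}(X)$ carried by a family $\cQ$ with $|\cQ|_{l+1}\le C|\cP|_l^{(l+1)/l}$.
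\end{lemma}

\begin{proof}[Proof of Lemmas \ref{lem:step} and \ref{lem:isop}]
We use induction on $l$. If $l\ge2$, assume Lemma \ref{lem:isop} for $l-1$. We first prove Lemma \ref{lem:step} for $l$. The constants $C$ in this part do not depend on $\alpha$, which is small and at most $128^{-l}$.

We may assume that $A\subset\bigcup\cP$. Write $V(x,t):=|\cP[B(x,t)]|_l$. For $x\in A$ we have $V(x,t)\ge\alpha t^l$ when $t$ is small. Let $t_x$ be the largest number of the form $2^{-j}t_0$, $j\ge0$, with this property. Then $t_x\le t_0/2$ and
\begin{equation}\label{eq:stopping}
V(x,t_x)\ge\alpha t_x^l,\qquad V(x,32t_x)<32^l\alpha t_x^l.
\end{equation}
In particular, the balls of $\cP[B(x,32t_x)]$ have radius at most $t_x/4$.

By the $5r$-covering lemma there are disjoint balls $B(x_i,3t_i)$, where $x_i\in A$ and $t_i:=t_{x_i}$, such that the balls $B(x_i,15t_i)$ cover $A$. The balls of $\cP[B(x_i,t_i)]$ lie in $B(x_i,3t_i/2)$, so these subfamilies are disjoint. Thus \eqref{eq:stopping} gives $\alpha\sum t_i^l\le|\cP|_l<\infty$ and $|\cP[A]|_l\le32^l\alpha\sum t_i^l$. Keep finitely many indices that account for at least half of $\sum t_i^l$. From now on sums run over these indices. Put $v:=\frac\alpha2\sum t_i^l$, so that $|\cP[A]|_l\le4\cdot32^lv$.

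By \eqref{eq:slice cover} and \eqref{eq:stopping} we can choose $\tau_i\in(3t_i/2,2t_i)$ such that $P_i:=P\res B(x_i,\tau_i)$ is an integral current and $\partial P_i$ is carried by a family $\cS_i$ with
\[
|\cS_i|_{l-1}\le C\alpha t_i^{l-1}.
\]
If $l=1$ and $\alpha$ is small, then $\cS_i$ is empty, so $\partial P_i=0$; we put $N_i:=0$ and $\cN_i:=\emptyset$. If $l\ge2$, the induction hypothesis gives $N_i\in\bI_l(X)$ with $\partial N_i=\partial P_i$, carried by a family $\cN_i$ with $|\cN_i|_l\le C\alpha^{l/(l-1)}t_i^l$. After pushing forward by the radial retraction, which is $2$-Lipschitz, we may assume that $N_i$ is supported in $B(x_i,2t_i)$. We fix $\alpha$ so small that in both cases
\[
|\cN_i|_l\le\tfrac12\alpha t_i^l .
\]

The cycle $P_i-N_i$ is supported in $B(x_i,2t_i)$ and carried by $\cP[B(x_i,2t_i)]\cup\cN_i$, whose radii are at most $t_i$. By \eqref{eq:cone} it bounds a current $Q_i$ that is supported in the same ball and carried by a family $\cQ_i$ with $|\cQ_i|_{l+1}\le C\alpha t_i^{l+1}$. Let
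\[
Q:=\sum Q_i,\quad\cQ:=\bigcup\cQ_i,\quad\cN:=\bigcup\cN_i,\quad\cP':=\cP\setminus\bigcup\cP[B(x_i,t_i)].
\]
Then
\[
P-\partial Q=P\res\Big(X\setminus\bigcup B(x_i,\tau_i)\Big)+\sum N_i
\]
is carried by $\cP'\cup\cN$. We have $|\cP'|_l\le|\cP|_l-2v$ and $|\cN|_l\le v$, and also $|\cQ|_{l+1}+|\cN|_{l+1}\le C\alpha\sum t_i^{l+1}\le Ct_0v$. This proves Lemma \ref{lem:step} for $l$.

We turn to Lemma \ref{lem:isop} for $l$, where we may assume that $P\ne0$. Put $V_n:=(1-1/C_1)^n|\cP|_l$ and $P^0:=P$. Suppose that the cycle $P^n$ is carried by a family $\cP^n$ with $|\cP^n|_l\le V_n$. Discard the balls that miss $\spt P^n$, and apply Lemma \ref{lem:step} with $A=\spt P^n$ and $t_0=(2V_n/\alpha)^{1/l}$. We get a cycle $P^{n+1}=P^n-\partial Q^n$ carried by a family $\cP^{n+1}$ with $|\cP^{n+1}|_l\le V_{n+1}$. Here $Q^n$ is carried by a family $\cQ^n$ with $|\cQ^n|_{l+1}\le CV_n^{(l+1)/l}$.

The numbers $t_0$ decay geometrically, so all the $P^n$ are supported in one fixed ball. By \eqref{eq:cone}, for large $n$ the cone over $P^n$ is carried by a family $\cB$ with $|\cB|_{l+1}\le|\cP|_l^{(l+1)/l}$. The sum of this cone and $Q^0+\dots+Q^{n-1}$ is the required current.
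\end{proof}

The next proposition is the main step. It turns separate approximations of $T$ on small balls into a single approximation, although the balls may have unbounded overlap.

\begin{proposition}\label{prop:uniform}
There is $\beta=\beta(k)\in(0,1)$ with the following property. Suppose that $G\subset X$ and $\rho_0>0$ satisfy
\[
\vartheta(x,r)<\beta\qquad\text{for all }x\in G\text{ and }0<r\le\rho_0.
\]
Then for every $\eps>0$ there are $Z\in\bI_k(X)$ and families $\cR$ and $\cP_0$ such that $\cR$ carries $T-Z$, the set $G\setminus\bigcup\cP_0$ is $\Vert\partial Z\Vert$-negligible, and
\[
|\cR|_k<\eps,\qquad|\cP_0|_m<\eps.
\]
\end{proposition}

\begin{proof}
Let $\alpha$ and $C_1$ be given by Lemma \ref{lem:step} with $l=m$; if $m=0$, let both be $1$. Put
\[
\Lambda:=2^{k+5},\quad c:=\frac1{2C_1},\quad\delta:=\min\Big\{8^{-k},\frac{\alpha c^m}{2\Lambda^k}\Big\},\quad\beta:=2^{-k-4}\delta.
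\]
Call a triple $(Z,\cR,\cP)$ \emph{admissible} if $Z\in\bI_k(X)$, the family $\cR$ carries $T-Z$, and $\cP$ is a subfamily of $\cR$ that carries $\partial Z$. For $\rho>0$, the \emph{cost} of the triple is
\[
|\cR|_k+\rho|\cP|_m.
\]
Let $E_\rho$ be the infimum of the costs. Then $E_\rho\to0$ as $\rho\to0$. To see this, fix $Z$ close to $T$ in mass and apply \eqref{eq:mass to cover} to $T-Z$ and to $\partial Z$. The family $\cP$ can be taken with $|\cP|_m\le C\Vert\partial Z\Vert(X)+1$ and with radii so small that $|\cP|_k$ is as small as we wish.

Choose $J\in\N$ so large that $\rho:=2^{-J}\rho_0/\Lambda$ satisfies $2E_\rho<\min\{\eps,\delta\rho_0^k\}$. Choose $\eta>0$ with
\[
2\eta<\min\{\eps,\ \delta\rho^k,\ \eps\rho/C_1\},
\]
and fix an admissible triple $(Z,\cR,\cP)$ of cost less than $E_\rho+\eta$. Its cost is less than $\min\{\eps,\delta\rho_0^k\}$. We will show that $|\cP[G]|_m<\eps$. Then $\cP_0:=\cP[G]$ has the require properties.

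Fix $x\in G$ and put
\[
e(L):=|\cR[B(x,L)]|_k+\rho|\cP[B(x,L)]|_m .
\]

\paragraph{Claim:} $e(L)\le\delta L^k$ for $L=2^{-j}\rho_0$, $j=0,\dots,J$.

\paragraph{Proof:} The case $j=0$ follows from the bound on the total cost. Assume the claim for some $L\ge2\Lambda\rho$. Since $\vartheta(x,L)<\beta$, there are $Z'\in\bI_k(X)$ and families $\cR'$ and $\cP'$ that carry $(T-Z')\res B(x,L)$ and $(\partial Z')\res B(x,L)$, with
\[
|\cR'|_k<\beta L^k,\qquad|\cP'|_m<\beta L^m.
\]
The balls of $\cP'$ have radius at most $L$; when $m=0$ there are none. So $|\cP'|_k\le\beta L^k$.

The current $(Z'-Z)\res B(x,L)$ is carried by $\cS:=\cR[B(x,L)]\cup\cR'$, and $|\cS|_k\le2\delta L^k$. By \eqref{eq:slice cover} we can choose $\tau\in(3L/4,L)$ such that
\[
\widetilde Z:=Z+(Z'-Z)\res B(x,\tau)
\]
is integral, the slice $\langle Z'-Z,\tau\rangle$ is carried by $\cS_\tau$, and $|\cS_\tau|_m\le16\delta L^m$. Writing $B:=B(x,\tau)$, we have
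\begin{align*}
T-\widetilde Z&=(T-Z)\res(X\setminus B)+(T-Z')\res B,\\
\partial\widetilde Z&=(\partial Z)\res(X\setminus B)+(\partial Z')\res B+\langle Z'-Z,\tau\rangle.
\end{align*}
Since $e(L)\le\delta L^k$, every ball of $\cR[B(x,L/2)]$ has radius at most $L/8$. Such a ball lies in $B(x,3L/4)$, so it meets neither $X\setminus B$ nor the boundary sphere of $B$. Hence $\widetilde Z$ forms an admissible triple with the families
\begin{align*}
\widetilde\cR&:=\big(\cR\setminus\cR[B(x,L/2)]\big)\cup\cR'\cup\cP',\\
\widetilde\cP&:=\big(\cP\setminus\cP[B(x,L/2)]\big)\cup\cP'\cup\cS_\tau.
\end{align*}
Its cost is at least $E_\rho$. Therefore
\[
e(L/2)\le2\beta L^k+\rho(\beta+16\delta)L^m+\eta\le\Big(3\beta+\frac{8\delta}\Lambda\Big)L^k+\eta\le\delta(L/2)^k,
\]
by the choice of $\beta$, $\Lambda$ and $\eta$. This proves the claim.

\medskip
For $j=J$ the claim gives
\[
|\cP[B(x,\Lambda\rho)]|_m\le\delta\Lambda^k\rho^m\le\tfrac12\alpha(c\rho)^m\qquad\text{for every }x\in G.
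\]
If $m=0$, this means that $\cP[G]$ is empty, and we are done. If $m\ge1$, then since $16c\le\Lambda$, we can apply Lemma \ref{lem:step} with $P=\partial Z$, $A=G$ and $t_0=c\rho$. In the notation of that lemma, the triple
\[
(Z-Q,\ \cR\cup\cQ\cup\cN,\ \cP'\cup\cN)
\]
is admissible. Its cost exceeds that of $(Z,\cR,\cP)$ by at most $C_1t_0v-\rho v=-\rho v/2$. Hence $v\le2\eta/\rho$, and $|\cP[G]|_m\le C_1v<\eps$.
\end{proof}

To remove the uniformity assumption we need a covering lemma.

\begin{lemma}\label{lem:light}
Let $\cW$ be a family with $|\cW|_m<\infty$, and let $\kappa,\eps>0$. For every sufficiently small $\rho_0>0$ there is a family $\cW'$ with $|\cW'|_m<\eps$ such that
\[
|\cW[B(x,2r)]|_m<\kappa r^m\qquad\text{whenever }x\notin\textstyle\bigcup3\cW\cup\bigcup\cW'\text{ and }0<r\le\rho_0.
\]
\end{lemma}

\begin{proof}
Let $\cW_1$ consist of the balls of $\cW$ with radius less than $\rho_0$. If $\rho_0$ is small, then $|\cW_1|_m<20^{-m}\kappa\eps$. Suppose that $x\notin\bigcup3\cW$ and that the inequality fails at $x$ for some $r=r_x\le\rho_0$. A ball $B(z,s)\in\cW[B(x,2r)]$ satisfies $3s<d(x,z)\le s+2r$, so $s<r$. It therefore belongs to $\cW_1$ and lies in $B(x,4r)$. Choose disjoint balls $B(x_i,4r_{x_i})$ such that the family $\cW':=\{B(x_i,20r_{x_i})\}$ covers all such points $x$. Then $\kappa\sum r_{x_i}^m\le|\cW_1|_m$, and so $|\cW'|_m<\eps$.
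\end{proof}

With $\beta$ from Proposition \ref{prop:uniform} and $C_0$ from Lemma \ref{lem:theta}, we now fix
\[
\kappa:=3^{-m}\beta/2,\qquad\gamma:=3^{-k}\beta/C_0,\qquad\Sigma:=\Sigma_\gamma T.
\]
The following is an analog for currents of the relative isoperimetric inequality with the measure theoretic boundary in place of the perimeter.

\begin{proposition}\label{prop:nested}
If $\Sigma\cap B(x,2r)$ is covered by a family $\cW$ with $|\cW|_m<\kappa r^m$, then $\vartheta(x,r)<\beta$.
\end{proposition}

\begin{proof}
Call a ball $B(z,s)$ \emph{bad} if
\[
B(z,2s)\subset B(x,2r),\qquad|\cW[B(z,2s)]|_m<\kappa s^m,\qquad\vartheta(z,s)\ge\beta.
\]
We must show that $B(x,r)$ is not bad.

We claim that for every bad ball $B(z,s)$ there is a bad ball $B(z',s')$ with $z'\in B(z,s)$ and $s'\le s/4$. Suppose not. Let $\eps>0$ and apply Lemma \ref{lem:light} to $\cW_0:=\cW[B(z,2s)]$ with some $\rho_0\le s/4$. Put
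\[
G:=B(z,s)\setminus\Big(\bigcup3\cW_0\cup\bigcup\cW'\Big).
\]
If $z'\in G$ and $s'\le\rho_0$, then $B(z',2s')\subset B(z,2s)$, and $B(z',s')$ satisfies the first two conditions for being bad. Hence $\vartheta(z',s')<\beta$. Let $Z$, $\cR$ and $\cP_0$ be given by Proposition \ref{prop:uniform}. The current $(\partial Z)\res B(z,s)$ is carried by $3\cW_0\cup\cW'\cup\cP_0$, and so
\[
\vartheta(z,s)\le s^{-k}\eps+3^m\kappa+2s^{-m}\eps.
\]
For small $\eps$ this is less than $\beta$. This contradiction proves the claim.

If $B(x,r)$ were bad, the claim would give bad balls $B(z_j,s_j)$ with $s_j\to0$ and $B(z_{j+1},2s_{j+1})\subset B(z_j,2s_j)$. By completeness, the balls $B(z_j,2s_j)$ have a common point $z$. Since $B(z_j,s_j)\subset B(z,3s_j)$, Lemma \ref{lem:theta} gives $\Theta(z,3s_j)\ge\gamma$ for all $j$. Thus $z\in\Sigma\cap B(x,2r)$, and $z$ lies in a ball of $\cW$, say of radius $a>0$. This ball meets every $B(z_j,2s_j)$, so $a^m<\kappa s_j^m$ for all $j$. That is impossible; when $m=0$, because $\kappa<1$.
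\end{proof}

We can now locate the boundaries of the one-dimensional slices of $T$. No bound on the multiplicity $\Theta^*$ is needed here.

\begin{proposition}\label{prop:slices}
Suppose that $\cH^m(\Sigma\cap\Omega)<\infty$, and let $\pi\colon X\to\R^m$ have $1$-Lipschitz components. For almost every $y$, the set $\Sigma_y:=\Sigma\cap\Omega\cap\pi^{-1}(y)$ is finite, and there are numbers $\theta_y(z)$ such that
\[
\partial T_y(f)=\sum_{z\in\Sigma_y}\theta_y(z)f(z)\qquad\text{for all }f\in\Lip_\Omega.
\]
\end{proposition}

\begin{proof}
Fix $\eps>0$. Choose a compact set $K\subset\Sigma\cap\Omega$ and a family $\cW$ covering $(\Sigma\cap\Omega)\setminus K$ with $|\cW|_m<\eps$. For $n\in\N$, let $F_n$ be the set of points at distance less than $1/n$ from $K\cup(X\setminus\Omega)$. Apply Lemma \ref{lem:light} with $\rho_0<1/(2n)$ to get a family $\cW_n'$ with $|\cW'_n|_m<2^{-n}$, and put
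\[
G_n:=X\setminus\Big(F_n\cup\bigcup3\cW\cup\bigcup\cW_n'\Big).
\]
If $x\in G_n$ and $r\le\rho_0$, then $\Sigma\cap B(x,2r)$ is covered by $\cW[B(x,2r)]$. So $\vartheta(x,r)<\beta$ by Proposition \ref{prop:nested}. Proposition \ref{prop:uniform} now gives $Z_n\in\bI_k(X)$ and families $\cR_n$ and $\cP_n\supset\cW_n'$ such that $\cR_n$ carries $T-Z_n$,
\[
\Vert\partial Z_n\Vert\text{ is concentrated on }F_n\cup\bigcup3\cW\cup\bigcup\cP_n,
\]
and $|\cR_n|_k+|\cP_n|_m\le3\cdot2^{-n}$.

The map $\pi$ sends a ball of radius $r$ into a cube of side $2r$. So $\pi(\bigcup3\cW)$ has outer measure at most $C\eps$. Similarly, $\pi(\bigcup\cP_n)$ has outer measure at most $C2^{-n}$, and $y\mapsto|\cR_n[\pi^{-1}(y)]|_1$ has upper integral at most $C2^{-n}$. By the Borel--Cantelli lemma and the properties of slices, almost every $y\notin\pi(\bigcup3\cW)$ has the following properties:
\begin{enumerate}
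\item[(a)] $\Sigma_y$ is finite;
\item[(b)] $\partial(Z_n)_y$ is concentrated on $F_n\cap\pi^{-1}(y)$ for all large $n$;
\item[(c)] $T_y-(Z_n)_y$ is carried by $\cR_n[\pi^{-1}(y)]$, and $|\cR_n[\pi^{-1}(y)]|_1\to0$.
\end{enumerate}
Fix such a $y$, and let $f\in\Lip_\Omega$ vanish in a neighborhood of $K_y:=K\cap\pi^{-1}(y)$. Since $K$ is compact, $f=0$ on $F_n\cap\pi^{-1}(y)$ for large $n$.

The push-forwards of $T_y$ and $(Z_n)_y$ under $f$ are currents on $\R$, given by functions $u,u_n\in L^1(\R)$. By (b), for large $n$ the derivative of $u_n$ is concentrated at the origin. Since $u_n$ is integrable, $u_n=0$. By (c), the function $u=u-u_n$ vanishes outside a union of intervals whose total length tends to zero with $n$. So $u=0$, and
\[
\partial T_y(f)=T_y(1,f)=\int_\R u=0.
\]

If $f\in\Lip_\Omega$ merely vanishes on $K_y$, we apply this to the truncations $\operatorname{sgn}(f)\max\{|f|-t,0\}$ and let $t\to0$. By the continuity of $T_y$ we again get $\partial T_y(f)=0$. Thus the functional $\partial T_y$ on $\Lip_\Omega$ vanishes on the common kernel of the evaluations at the points of the finite set $\Sigma_y$. It is therefore a linear combination of these evaluations. Since $\eps$ was arbitrary, this holds for almost every $y$.
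\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sufficiency}]
We have $\cH^m(\Sigma\cap\Omega)\le\nu(\Omega)/\gamma<\infty$, so Proposition \ref{prop:slices} applies. Fix $f\in\Lip_\Omega$ and a map $\pi$ with $1$-Lipschitz components.

For a ball $B=B(x,r)$, let $\phi_B\colon X\to[0,1]$ be a $2/r$-Lipschitz function that equals $1$ on $B(x,r/2)$ and $0$ outside $B$. For any $Z\in\bI_k(X)$ and almost every $y$,
\[
|\partial T_y(\phi_B)|\le\frac2r\Vert(T-Z)_y\Vert(B)+\Vert\partial Z_y\Vert(B).
\]
Integrating in $y$ and taking the infimum over $Z$ gives
\begin{equation}\label{eq:multiplicity}
\int|\partial T_y(\phi_B)|\,dy\le2r^m\Theta(x,r).
\end{equation}

Let $A:=\{x\in\Sigma\cap\Omega:\,\Theta^*(x)<\infty\}$. The rest of $\Sigma\cap\Omega$ is $\cH^m$-negligible, so $\Sigma_y\subset A$ for almost every $y$. Fix $n\in\N$. We partition $A$ into countably many Borel sets $A_i$ of diameter at most $1/n$, for which there are $a_i>0$ and $r_i\in(0,1/n)$ such that
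\[
a_i\le\Theta^*(x),\qquad\Theta(x,r)\le3a_i,\qquad\dist(x,X\setminus\Omega)>2r_i
\]
for all $x\in A_i$ and $r\le r_i$. For each $i$, choose balls $B(x,r)$ with $x\in A_i$ and $r\le r_i$, such that the balls $B(x,r/2)$ cover $A_i$ and
\[
\sum r^m\le C\cH^m(A_i)+\frac{2^{-i}}{na_i}.
\]
Let $\cV_n$ be the family of all these balls. On a ball chosen for $A_i$ we have $|f|\le\inf_{A_i}|f|+2\Lip(f)/n$. So \eqref{eq:multiplicity} gives
\begin{equation}\label{eq:sum}
\limsup_{n\to\infty}\int\sum_{B\in\cV_n}\Big(\sup_B|f|\Big)|\partial T_y(\phi_B)|\,dy\le C\int|f|\,d\nu.
\end{equation}

Now fix $y$ for which Proposition \ref{prop:slices} holds and $\Sigma_y\subset A$. For large $n$, each $z\in\Sigma_y$ lies in the concentric half of a ball $B\in\cV_n$ that contains no other point of $\Sigma_y$. For this ball, $\phi_B\in\Lip_\Omega$ and $\theta_y(z)=\partial T_y(\phi_B)$. Hence
\[
|\partial T_y(f)|\le\liminf_{n\to\infty}\sum_{B\in\cV_n}\Big(\sup_B|f|\Big)|\partial T_y(\phi_B)|.
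\]
By \eqref{eq:slices}, Fatou's lemma and \eqref{eq:sum}, we conclude that $|\partial T(f,\pi)|\le C\int|f|\,d\nu$. This is \eqref{eq:finite mass} with $\mu=C\nu$.
\end{proof}

\section{Applications and an example}\label{sec:applications}

First we return to subsets of a metric space. The Poincar\'e inequality can be replaced by the presence of an integral cycle. Such cycles exist, for example, on large classes of metric manifolds \cite{BMW}.

\begin{corollary}
Let $M\in\bI_k(X)$ be a cycle in a complete metric space, let $\mu:=\Vert M\Vert$, and suppose that $\limsup_{r\to0}r^{-k}\mu(B(x,r))\le a<\infty$ for all $x$. For a Borel set $E$, let $\partial^*E$ be the set of points of $\spt\mu$ where both $E$ and $X\setminus E$ have positive upper $\mu$-density. If $\cH^{k-1}(\partial^*E)<\infty$, then $M\res E$ is an integral current and
\[
\Vert\partial(M\res E)\Vert\le Ca\,\cH^{k-1}\res\partial^*E.
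\]
\end{corollary}

\begin{proof}
Let $T:=M\res E$. The choices $Z=0$ and $Z=M$ give
\[
\Theta(T,x,r)\le r^{-k}\min\{\mu(B(x,r)\cap E),\,\mu(B(x,r)\setminus E)\}.
\]
So $\Theta^*(T,\cdot)\le a\chi_{\partial^*E}$, and Theorem \ref{thm:main} applies.
\end{proof}

Next let $\Omega\subset\R^n$ be bounded and open, let $2\le q\le n$, and let $u$ be a map in $W^{1,q-1}(\Omega;\mathbb S^{q-1})$. Its topological singularities are described by the distributional Jacobian $Ju$, which in general is not a measure. Put
\[
e_u(x):=\limsup_{r\to0}r^{q-1-n}\int_{B(x,r)}|Du|^{q-1}.
\]

\begin{corollary}
There are $\gamma'>0$ and $C$, depending only on $n$, such that if $\nu_u:=e_u\cH^{n-q}\res\{e_u\ge\gamma'\}$ is a finite measure on $\Omega$, then $Ju$ is a measure and $|Ju|\le C\nu_u$. In particular, $Ju=0$ if $e_u<\gamma'$ at $\cH^{n-q}$-almost every point.
\end{corollary}

\begin{proof}
Let $k:=n-q+1$. By \cite[Section 3]{ABO}, for almost every $y\in\mathbb S^{q-1}$ the level set $u^{-1}(y)$ defines a current $N_y\in\cI_k(\R^n)$ whose boundary in $\Omega$ is a fixed nonzero multiple of the Hodge dual of $Ju$. By the coarea formula,
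\[
\int_{\mathbb S^{q-1}}\Vert N_y\Vert(A)\,dy\le C\int_A|Du|^{q-1}
\]
for Borel sets $A\subset\Omega$. Let $T$ be one of the currents $N_y$. Let $x\in\Omega$ and let $r$ be small. For almost every $y$, the current $T-N_y$ has no boundary in $\Omega$. Its restriction $Z$ to a suitable ball slightly larger than $B(x,r)$ is therefore integral and has no boundary in $B(x,r)$. Thus $\Theta(T,x,r)\le r^{-k}\Vert N_y\Vert(B(x,r))$. Averaging in $y$ gives $\Theta^*(T,\cdot)\le Ce_u$ in $\Omega$, and we apply Theorem \ref{thm:sufficiency} with $\gamma':=\gamma/C$.
\end{proof}

Lahti \cite{L1} proved that $1$-almost every curve from the measure theoretic interior $I_E$ of a set $E$ to its measure theoretic exterior $O_E$ meets the fine boundary of $I_E$. He asked whether the fine boundary can be replaced by $\partial^*E$. It cannot, even in the plane. So an argument on individual curves has to use some information on the size of $\partial^*E$.

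\begin{example}\label{ex:curves}
Let $K\subset\R^2$ be the product of two middle-thirds Cantor sets. For each of its squares of side $3^{-n}$, join the center to the centers of the four subsquares by paths that run first horizontally and then vertically. These are the paths of generation $n$. Their lengths and their distances from $K$ are comparable to $3^{-n}$, the distances being at least $3^{-n}/18$. Let $w_n:=4^{-n}/100$, and let $E$ be the union of the open $w_n$-neighborhoods of the paths of generation $n$, over all $n\ge0$. These tubes have bounded overlap.

For $x\in K$, the ball $B(x,3^{-j})$ meets only tubes of generations $n\ge j-4$. It meets at most $C4^{n-j}$ tubes of generation $n$, and each has area at most $C12^{-n}$. So $|E\cap B(x,3^{-j})|\le C12^{-j}=o(9^{-j})$, and $K\subset O_E$.

For $x\in K$ and $v\in\R^2$ with $|v|<1$, follow the paths that lead to $x$, with the path of generation $n$ translated by $w_nv$. Connect consecutive paths by radial segments. This gives a rectifiable curve $\sigma_{x,v}$ that lies in $E\subset I_E$ except for its end point $x\in O_E$. It does not meet $\partial^*E$.

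Choose $x$ according to the natural probability measure on $K$, and $v$ uniformly. A given tube of generation $n$ is used with probability $4^{-n-1}$, and the part of the curve assigned to it is spread over a width $w_n$. So its expected length measure has density at most $C4^{-n}/w_n\le C$. Hence the expectation of $\int_{\sigma_{x,v}}g\,ds$ is at most $C\int_{\R^2}g$ for every Borel function $g\ge0$. The curves $\sigma_{x,v}$ therefore form a family of positive $1$-modulus.
\end{example}

Two refinements of Theorem \ref{thm:main} are known for subsets of $\R^n$, by \cite{L3} and by \cite[4.5.11]{Fed}. We do not know whether they hold in higher codimension.

\begin{openproblem}
Can $\Sigma_\gamma T$ be replaced in Theorem \ref{thm:main} by the set of points $x$ with $\liminf_{r\to0}\Theta(T,x,r)\ge\gamma$? For $X=\R^n$, can $\cH^{k-1}$ be replaced in condition (2) by the integralgeometric measure?
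\end{openproblem}

\end{document}
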